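\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\llangle}{\langle\!\langle}
\newcommand{\rrangle}{\rangle\!\rangle}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hL}{\widehat{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cH}{\mathcal{H}}

\begin{document}
\title[The Hopf property for relatively hyperbolic groups]
{Groups hyperbolic relative to locally Hopfian subgroups are Hopfian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every non-injective epimorphism from a finitely generated
relatively hyperbolic group to itself has a power which, up to conjugation,
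maps a finitely generated parabolic subgroup onto itself non-injectively.
Hence the group is Hopfian if its finitely generated parabolic subgroups are.
For epimorphisms that preserve parabolicity, we determine exactly which
peripheral subgroups give rise to counterexamples to Osin's problem on the
Hopf property.
\end{abstract}

\maketitle

\section{Introduction}

A group is {\em Hopfian} if all its surjective endomorphisms are injective.
We call it {\em locally Hopfian} if all its finitely generated subgroups are
Hopfian. Osin \cite[Problem~5.5]{Osin} asked whether a finitely generated
relatively hyperbolic group inherits the Hopf property from its peripheral
subgroups. Kim and Lee \cite{KL} found a counterexample. Kim, Arap kyzy and
Lee \cite{KAL} then extracted a general construction from it and obtained a
torsion-free counterexample. Both papers start from a non-injective
endomorphism of the peripheral subgroup and extend it to a surjective
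endomorphism of a larger group. It is natural to ask whether the Hopf property
can fail for any other reason, and what hypothesis repairs Osin's statement.

In the positive direction, hyperbolic groups are Hopfian by Sela \cite{Sela}
and Reinfeldt and Weidmann \cite{RW}. Groves and Hull \cite{GH} proved that a
group hyperbolic relative to equationally noetherian subgroups is equationally
noetherian, and hence Hopfian if finitely generated. They also pointed out
that their method does not reach peripheral subgroups such as simple groups
containing a non-Hopfian group \cite[Example~3.16]{GH}. Mangioni and Sisto
\cite[Theorem~5.7]{MS} treated peripheral subgroups that are $\Z$-central
extensions of hyperbolic groups. Residually finite groups are locally Hopfian
by Mal'cev's theorem, but they need not be equationally noetherian. Moreover,
residual finiteness does not pass from the peripheral subgroups to the whole
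group, by the recent construction of a hyperbolic group that is not residually
finite \cite{OAI}.

We say that a group $H$ is {\em eventually Hopfian} if every endomorphism
$\varphi$ of $H$ with $\varphi^2(H)=\varphi(H)$ is injective on $\varphi(H)$.
For finitely generated groups,
\[
\text{locally Hopfian}\ \Longrightarrow\ \text{eventually Hopfian}\
\Longrightarrow\ \text{Hopfian}.
\]
Our main result describes where every counterexample to Osin's problem comes
from.

\begin{theorem}\label{thm:main}
Let $G$ be a finitely generated group hyperbolic relative to
$\{H_1,\dots,H_k\}$, and let $\psi\colon G\to G$ be a non-injective
epimorphism. Then there is an index $i$ with the following two properties.
\begin{enumerate}[\rm (i)]
\item There are $m\ge1$, $g\in G$ and a finitely generated subgroup
$Q\le H_i$ such that $x\mapsto g\psi^m(x)g^{-1}$ restricts to a non-injective
epimorphism $Q\to Q$.
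\item Suppose that $\psi$ maps parabolic subgroups to parabolic subgroups, or
that every acylindrically hyperbolic quotient of $H_i$ has Serre's property
{\rm FA}. Then $H_i$ is not eventually Hopfian.
\end{enumerate}
These conclusions are sharp in the following sense.
\begin{enumerate}[\rm (i)]
\setcounter{enumi}{2}
\item Every finitely generated group $H$ that is not eventually Hopfian is a
proper subgroup of a finitely generated group $G$ which is hyperbolic relative
to $H$ and has a non-injective epimorphism $\psi\colon G\to G$ with
$\psi(H)\le H$. If $H$ is torsion-free or finitely presented, then so is $G$.
\item There is a finitely generated non-Hopfian group which is hyperbolic
relative to a subgroup $H$ all of whose nontrivial endomorphisms are
injective. In particular, the hypothesis in {\rm (ii)} cannot be omitted.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:main}
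\begin{enumerate}[\rm (1)]
\item A finitely generated group hyperbolic relative to locally Hopfian
subgroups, for instance to residually finite subgroups, is Hopfian.
\item A finitely generated group $H$ is eventually Hopfian if and only if, for
every $G$ hyperbolic relative to $H$, every epimorphism $G\to G$ sending $H$
into a conjugate of $H$ is injective.
\item Let $H$ be a finitely generated group which has property {\rm FA} or has
no acylindrically hyperbolic quotient. Then all groups hyperbolic relative to
$H$ are Hopfian if and only if $H$ is eventually Hopfian.
\end{enumerate}
\end{corollary}

\begin{remark}
\begin{enumerate}[\rm (1)]
\item By Corollary~\ref{cor:main}(1), Osin's problem has a positive answer for
every class of Hopfian groups that is closed under taking finitely generated
subgroups. Finitely generated equationally noetherian groups form one such
class.
\item Simple groups and groups without non-abelian free subgroups have no
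acylindrically hyperbolic quotient \cite{DGO}. Thus a finitely generated group
hyperbolic relative to simple subgroups is Hopfian, whatever these subgroups
contain. The same holds for Thompson's group $F$ as a peripheral subgroup,
since it has no non-abelian free subgroup and its proper quotients are
abelian \cite{CFP}.
\item For an arbitrary finitely generated $H$, consider the assertion that all
groups hyperbolic relative to $H$ are Hopfian. Being locally Hopfian is
sufficient for it, but not necessary by (2). Being eventually Hopfian is
necessary, but not sufficient by Theorem~\ref{thm:main}(iv). We do not have an
intrinsic criterion covering all $H$.
\end{enumerate}
\end{remark}

The paper is arranged as follows. Section~\ref{sec:prelim} states the known
results that we use. In Section~\ref{sec:i} we prove (i). Following Sela
\cite{Sela}, we study the quotient of $G$ by $\bigcup_n\ker\psi^n$ through its
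JSJ decomposition and its actions on $\R$-trees. The distinction between
divergent and non-divergent sequences of homomorphisms, and the use of
splittings over limits of parabolic subgroups for the latter, follow Groves
and Hull \cite{GH}. In place of noetherianity and the shortening argument, we
use the automorphism induced by $\psi$, and the main step is to build a tree
invariant under a power of it. Part (ii) is deduced in Section~\ref{sec:ii}.
Section~\ref{sec:iii} proves (iii) by a variant of the image extension theorem
of \cite{KAL}. Section~\ref{sec:iv} proves (iv) by Osin's method of iterated
small cancellation quotients \cite{OsinSC}.

\section{Preliminaries}\label{sec:prelim}

Finite groups count as virtually cyclic, and $\N=\{1,2,\dots\}$. Trees are
simplicial, with actions without inversion, unless they are called $\R$-trees.

\subsection{Relatively hyperbolic groups}

Let $G$ be generated by a finite set $X_0$ and hyperbolic relative to
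$\{H_1,\dots,H_k\}$ in the sense of \cite{Osin}. The $H_i$ are then finitely
generated, and we discard the finite ones. A subgroup is {\em parabolic} if it
is conjugate into some $H_i$, and {\em elementary} if it is parabolic or
virtually cyclic. An element $g$ of infinite order that is not parabolic is
{\em hyperbolic}; it lies in a unique maximal virtually cyclic subgroup
$E(g)$. Let $(X,d)$ be the Cayley graph of $G$ with respect to
$X_0\sqcup H_1\sqcup\dots\sqcup H_k$. We use three standard facts.

\begin{enumerate}[(R1)]
\item There is a constant $C$ such that every finite subgroup of order $>C$ is
parabolic, and every elementary subgroup of order $>C$ lies in a unique
maximal elementary subgroup. The latter is its own normalizer, and is some
$E(g)$ or a conjugate of some $H_i$. Also $|gH_ig^{-1}\cap H_j|\le C$ unless
$i=j$ and $g\in H_i$. See \cite[Section~3]{GLs}.
\item The graph $X$ is hyperbolic and $G$ acts on it acylindrically
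\cite[Proposition~5.2]{OsinAH}. A non-elementary subgroup contains two
independent loxodromic elements. So it is acylindrically hyperbolic, and its
centralizer has order $\le C$. If it is generated by a finite set $F$, then
$\{y\in X: d(y,fy)\le r \text{ for all } f\in F\}$ is bounded for every $r$.
\item Call two edges of $X$ {\em linked} if, for some $i$, both are labelled
by letters of $H_i$ and lie in the same coset $gH_i$. There is a constant $D$
such that, if an edge of a closed path of length $\ell$ is labelled by
$h\in H_i$ and is linked to no other edge of the path, then
$|h|_{X_0}\le D\ell$ \cite[Lemma~2.27]{Osin}.
\end{enumerate}

\begin{lemma}\label{lem:N}
There is $N\ge C$ such that, if $F$ is a finite subset of $cH_ic^{-1}$ with
$|F|>N$, then $\max_{f\in F}d(y,fy)\ge d(y,c)-N$ for all $y\in X$.
\end{lemma}

\begin{proof}
Each $f\in F$ moves $c$ by at most $1$. If the inequality fails, then the
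Gromov product $(y\cdot fy)_c$ exceeds $N-1$ for all $f\in F$. Hence the point
of $[c,y]$ at distance $N-1$ from $c$ is moved by each $f\in F$ by at most a
constant depending only on $X$. For large $N$ this contradicts acylindricity.
\end{proof}

\begin{theorem}\label{thm:comb}
Let $G$ be a finitely generated group hyperbolic relative to a finite
collection $\mathbb H$.
\begin{enumerate}[\rm (a)]
\item If $g$ is hyperbolic, then $G$ is hyperbolic relative to
$\mathbb H\cup\{E(g)\}$ {\rm\cite[Corollary~1.7]{OsinE}}.
\item The HNN-extension of $G$ along a monomorphism from $A\in\mathbb H$ to
another member of $\mathbb H$ is hyperbolic relative to
$\mathbb H\setminus\{A\}$. If $\mathbb H=\{A\}$ and $A$ is a subgroup of a
finitely generated group $H$, then $G*_AH$ is hyperbolic relative to $H$
{\rm\cite{Dahmani,OsinC}}.
\item If $A\in\mathbb H$ is hyperbolic relative to a finite, possibly empty,
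collection $\mathbb A$, then $G$ is hyperbolic relative to
$(\mathbb H\setminus\{A\})\cup\mathbb A$ {\rm\cite[Corollary~1.14]{DS}}.
\end{enumerate}
\end{theorem}

The next statement is the torsion-free case of \cite[Theorem~2.4]{OsinSC},
with the relator as in its proof. In this case every non-elementary subgroup
is suitable in the sense of that theorem \cite[Section~3]{AMO}.

\begin{theorem}\label{thm:sc}
Let $\Gamma$ be torsion-free and hyperbolic relative to $Q$, let $S\le\Gamma$
be non-elementary, and let $z\in\Gamma$. There is $w\in S$ such that
$\Gamma/\llangle zw\rrangle$ is torsion-free, $Q$ embeds in it, and it is
hyperbolic relative to the image of $Q$.
\end{theorem}

\subsection{JSJ decompositions}

Let $J$ be a finitely generated group. A minimal $J$-tree has finite quotient,
and each vertex group is generated by finitely many elements together with the
incident edge groups of the quotient graph of groups \cite[Section~1]{Gui}.

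Let $\cA$ and $\cH$ be families of subgroups of $J$, closed under conjugation
and taking subgroups. A tree is {\em relative to $\cH$} if all members of
$\cH$ are elliptic in it. An {\em $(\cA,\cH)$-tree} is a minimal such tree
with edge stabilizers in $\cA$. A tree $T$ {\em dominates} $T'$ if subgroups
elliptic in $T$ are elliptic in $T'$. A subgroup is {\em universally elliptic}
if it is elliptic in all $(\cA,\cH)$-trees, and {\em small} if in each of them
it fixes a point or an end or preserves a line. A {\em JSJ tree} is an
$(\cA,\cH)$-tree with universally elliptic edge stabilizers that dominates all
other such trees. Its vertex stabilizers are {\em rigid} if universally
elliptic, and {\em flexible} otherwise.

\begin{theorem}[{\cite[Section~3.3 and Lemma~8.2]{GL}}]\label{thm:linnell}
Let $c\ge1$. There is a minimal $J$-tree relative to $\cH$, with edge
stabilizers of order $\le c$, which dominates all such trees. If it is a
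point, then there are finitely many finitely generated members of $\cH$
relative to which $J$ does not split over a subgroup of order $\le c$.
\end{theorem}

\begin{theorem}[{\cite[Section~8]{GL}}]\label{thm:jsj}
Suppose that $\cA$ contains all virtually cyclic subgroups and consists of
small subgroups, and that $J$ does not split relative to $\cH$ over a subgroup
of order $\le2C$. Suppose that every $(\cA,\cH)$-tree $T$ dominates an
$(\cA,\cH)$-tree $T^*$ such that arcs of length $3$ in $T^*$ have stabilizers
of order $\le C$, edge stabilizers of $T^*$ are elliptic in $T$, and subgroups
elliptic in $T^*$ but not in $T$ are small. Then a JSJ tree exists, and its
flexible vertex stabilizers are small or QH with finite fiber.
\end{theorem}

All we need about a QH group $V$ with finite fiber is that it is a hyperbolic
group and that $V\cap A$ is virtually cyclic for all $A\in\cH$.

Let $\mathcal E$ consist of the members of $\cA$ of order $>C$. A
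conjugation-invariant equivalence relation $\sim$ on $\mathcal E$ is
{\em admissible} if nested groups are equivalent and the following holds: if
$A\sim B$ fix vertices $a,b$ of a tree relative to $\cH$ with edge stabilizers
in $\mathcal E$, then the stabilizer of each edge of $[a,b]$ is equivalent to
$A$. In such a tree $T$, the edges with stabilizers in a given class form a
subtree, called a {\em cylinder}. The {\em tree of cylinders} $T_c$ is the
incidence graph between the set $V_0$ of vertices lying in at least two
cylinders and the set $V_1$ of cylinders. If $T$ is a point, we put
$T_c=V_0=T$. The tree $T_c$ is dominated by $T$ and depends only on the set of
elliptic subgroups of $T$ \cite{GLc}, \cite[Section~7]{GL}.

\subsection{Actions on $\R$-trees}

Let $f_n\colon\Gamma\to G$ be homomorphisms from a group with a finite
generating set $F$. Let $o_n\in G$ minimize
$\lambda_n=\max_{s\in F}d(o_n,f_n(s)o_n)$, and suppose that
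$\lambda_n\to\infty$ along an ultrafilter $\eta$. The quotient $W$ of $\Gamma$
by the elements killed by $\eta$-almost all $f_n$ acts without a global fixed
point on the $\R$-tree $\lim_\eta(X,d/\lambda_n,o_n)$. Let $Y$ be the minimal
subtree. An arc is {\em unstable} if a subarc has a larger pointwise
stabilizer.

\begin{theorem}[{\cite[Lemma~4.7]{GH}}]\label{thm:stab}
A subgroup of $W$ fixing an arc of $Y$, or both ends of a line of $Y$, is
finite-by-abelian. Stabilizers of tripods and of unstable arcs are finite of
uniformly bounded order.
\end{theorem}

Consequently Guirardel's structure theorem applies to $Y$.

\begin{theorem}[{\cite[Theorem~5.1]{Gui}}]\label{thm:rips}
Let $\cH_0$ be a finite family of subgroups of $W$ elliptic in $Y$. Either $W$
splits relative to $\cH_0$ over the stabilizer of an unstable arc or of an
infinite tripod, or $Y$ is a graph of actions in which each vertex action is
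simplicial, or axial (a line with dense orbits under a finitely generated
group of isometries), or of Seifert type (dual, modulo its kernel, to an
arational measured foliation on a compact $2$-orbifold).
\end{theorem}

\section{Proof of Theorem~1.1({\rm i})}\label{sec:i}

Let $G$ and $\psi$ be as in Theorem~\ref{thm:main}.

\subsection{The stable quotient and lifts}

Put $K=\bigcup_n\ker\psi^n$, and let $\pi\colon G\to L=G/K$ be the projection.
Then $\psi$ induces an automorphism $\nu$ of $L$. Let
$\hL=L\rtimes\langle t\rangle$, where $tgt^{-1}=\nu(g)$. The {\em degree} of
$gt^m\in\hL$ is $m$. A subgroup of $L$ is {\em $\tau$-invariant} if it is
normalized by $\tau\in\hL$. A finitely generated subgroup is {\em periodic} if
it is centralized by an element of positive degree.

For $g\in L$, choose a preimage $\tilde g\in G$ and put $g_n=\psi^n(\tilde g)$.
For a finitely generated $A\le L$, let $A_n\le G$ be generated by the elements
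$a_n$, where $a$ runs over a finite generating set. Different choices give the
same $g_n$ and $A_n$ for large $n$. Note that $\pi(A_n)=\nu^n(A)\cong A$, and
that for $\tau=gt^m$ and $a\in L$,
\begin{equation}\label{eq:shift}
(\tau a\tau^{-1})_n=g_n\,a_{n+m}\,g_n^{-1}\qquad\text{for large } n.
\end{equation}

A {\em lift} of an arbitrary subgroup $A\le L$ is a sequence of homomorphisms
$\sigma_n\colon A\to G$, defined for large $n$, with $\pi\sigma_n=\nu^n|_A$
and $\sigma_{n+1}=\psi\sigma_n$. We identify two lifts if their terms coincide
for large $n$, and say that $A$ {\em lifts} if it has a lift. For each
$a\in A$ we have $\sigma_n(a)=a_n$ for all $n$ beyond a bound depending on $a$.
So a finitely generated $A$ has at most one lift, and if it has one, then
$A_n\cong A$ for large $n$. Finitely presented subgroups lift, since $\psi^n$
kills any finite subset of $K$ for large $n$.

The group $\hL$ acts on lifts. If $\sigma$ is a lift of $A$ and $\tau=gt^m$,
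then
\[
(\tau\cdot\sigma)_n(\tau a\tau^{-1})=g_n\,\sigma_{n+m}(a)\,g_n^{-1}
\]
defines a lift of $\tau A\tau^{-1}$. Elements of $A$ fix every lift of $A$.

\begin{lemma}\label{lem:glue}
Let $A\le L$ act on a tree with finite quotient. Suppose that the vertex
stabilizers have lifts $\sigma^v$ such that $a\cdot\sigma^v=\sigma^{av}$ for
$a\in A$, and such that $\sigma^v$ and $\sigma^w$ restrict to the same lift of
the stabilizer of each edge $[v,w]$. Then $A$ lifts. In particular, $A$ lifts
if vertex stabilizers lift and edge stabilizers are finitely generated.
\end{lemma}

\begin{proof}
Take the Bass--Serre presentation of $A$. Map its vertex groups by
$\sigma^v_n$ and each stable letter $s$ to $s_n$. By hypothesis, the relations
attached to a given edge hold simultaneously for large $n$. There are finitely
many edges, so we obtain a lift. In the last assertion, choose lifts for
representatives of the vertex orbits and translate them. They agree on edge
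stabilizers by uniqueness.
\end{proof}

For $\tau=gt^m$ with $m>0$, put $\psi_\tau(x)=\tilde g\psi^m(x)\tilde g^{-1}$.
Then $\pi\psi_\tau(x)=\tau\pi(x)\tau^{-1}$, and $\psi_\tau^j$ is $\psi^{mj}$
followed by an inner automorphism. Hence, for finitely generated $B,B'\le G$,
\begin{equation}\label{eq:absorb}
\pi(B)\le\pi(B')\quad\Longrightarrow\quad
\psi_\tau^j(B)\le\psi_\tau^j(B')\ \text{ for large } j.
\end{equation}

\begin{lemma}\label{lem:sharp}
Let $\tau\in\hL$ have positive degree.
\begin{enumerate}[\rm (a)]
\item For every finitely generated $\tau$-invariant $A\le L$, there is a
unique finitely generated $A^\sharp\le G$ with $\pi(A^\sharp)=A$ and
$\psi_\tau(A^\sharp)=A^\sharp$. The map $A\mapsto A^\sharp$ preserves
inclusions.
\item Such a group $A$ lifts if and only if $\psi_\tau$ is injective on
$A^\sharp$. In particular, periodic subgroups lift, and $L$ does not.
\item A directed union $P$ of finitely generated $\tau$-invariant subgroups
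has at most one lift fixed by $\tau$. It has one if each of these subgroups
lifts.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Take a finitely generated $B$ with $\pi(B)=A$. Applying \eqref{eq:absorb}
to $B$ and $\psi_\tau(B)$ in both orders, we see that $\psi_\tau^j(B)$ is
eventually constant. This is $A^\sharp$. Uniqueness and monotonicity also
follow from \eqref{eq:absorb}.

(b) If $\sigma$ is a lift, then $\sigma_n\pi=\psi^n$ on $A^\sharp$ for some
$n$, so $\psi_\tau^n$ kills $K\cap A^\sharp$. An element of
$A^\sharp\cap\ker\psi_\tau$ equals $\psi_\tau^n(y)$ with $y\in K\cap A^\sharp$,
and is therefore trivial. Conversely, if $\psi_\tau$ is injective on
$A^\sharp$, then $\pi\colon A^\sharp\to A$ has an inverse $s$, and
$(\psi^ns)$ is a lift. If $\tau$ centralizes $A$, then $\psi_\tau$ fixes
$\psi_\tau^j(\tilde a)$ for $a\in A$ and large $j$, so it is the identity on
$A^\sharp$. For $A=L$ and $\tau=t$ we have $A^\sharp=G$.

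(c) If each subgroup lifts, the maps $s$ fit together by (a), and satisfy
$s(\tau a\tau^{-1})=\psi_\tau s(a)$. So $(\psi^ns)$ is a lift of $P$ fixed by
$\tau$. Now let $\sigma$ and $\sigma'$ be fixed by $\tau=gt^m$. There is $n_0$
such that both satisfy
$\sigma_n(\tau a\tau^{-1})=g_n\sigma_{n+m}(a)g_n^{-1}$ for all $a\in P$ and
$n\ge n_0$. Thus, on a $\tau$-invariant subgroup, agreement at time $n+m$
implies agreement at time $n$. On each finitely generated subgroup they agree
eventually. Hence $\sigma_{n_0}=\sigma'_{n_0}$ on $P$.
\end{proof}

\subsection{A rigid subgroup that does not lift}

Call $A\le L$ {\em elementary} (respectively {\em parabolic}) if, for every
finitely generated $B\le A$, the group $B_n$ is elementary (respectively
parabolic) for all large $n$. Both notions are $\hL$-invariant by
\eqref{eq:shift}.

\begin{lemma}\label{lem:elem}
\begin{enumerate}[\rm (a)]
\item Virtually cyclic and finite-by-abelian subgroups of $L$ are elementary.
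Finite subgroups of order $>C$ are parabolic.
\item An elementary $A\le L$ of order $>C$ lies in a unique maximal elementary
subgroup $M(A)$. This group is its own normalizer, and is parabolic if $A$ is.
\item An elementary subgroup which is not parabolic is locally virtually
cyclic, and its finite subgroups have order $\le C$.
\end{enumerate}
\end{lemma}

\begin{proof}
In (a), every finitely generated subgroup $B$ is finitely presented. So
$B_n\cong B$ for large $n$, and (R1) and (R2) apply.

For (b), fix a finitely generated $B\le A$ of order $>C$, and let $M_n$ be the
maximal elementary subgroup of $G$ containing $B_n$. By (R1), the group
$M(A)=\{g\in L:g_n\in M_n\text{ for large }n\}$ has the stated properties.

In (c), every large enough finitely generated subgroup $B$ has $B_n$ virtually
cyclic for infinitely many $n$, and $B$ is a quotient of $B_n$. The last
assertion follows from (a) and (b).
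\end{proof}

\begin{proposition}\label{prop:W}
After adding finitely many subgroups $E(g)$ to the peripheral structure of $G$,
there are an $L$-tree $\Sigma$ and a vertex stabilizer $W$ of $\Sigma$ with
the following properties.
\begin{enumerate}[\rm (a)]
\item The quotient $\Sigma/L$ is finite, edge stabilizers are virtually
cyclic, and $\hL$ permutes the infinite vertex stabilizers. Finitely generated
elementary subgroups that are not virtually cyclic are elliptic in $\Sigma$.
\item The group $W$ is finitely generated and does not lift.
\item Let $Y$ be a $W$-tree relative to the parabolic subgroups of $W$.
If its edge stabilizers are elementary and contain no infinite parabolic
subgroup, then $W$ fixes a point of $Y$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $T_0$ be the $L$-tree given by Theorem~\ref{thm:linnell} for $c=2C$ and
the family of parabolic subgroups. Its infinite vertex stabilizers are the
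maximal infinite subgroups elliptic in all trees of this kind, so $\hL$
permutes them. Let $J$ be a non-elementary one. It is finitely generated. Let
$\cA$ and $\cH$ consist of its elementary and its parabolic subgroups. By
maximality of $T_0$, edge stabilizers of $(\cA,\cH)$-trees have order $>2C$.
Members of $\cA$ are small by Lemma~\ref{lem:elem}(c).

Declare $A\sim B$ if $M(A)=M(B)$. This relation is admissible. Indeed, let
$A\sim B$ fix vertices $a,b$. If $\langle A,B\rangle$ is parabolic, it fixes a
vertex, so each edge of $[a,b]$ is fixed by $A$ or by $B$. Otherwise
$A\cap B$ is infinite by Lemma~\ref{lem:elem}(c), and it fixes $[a,b]$.
Stabilizers of cylinders have the form $J\cap M(A)$, and those of two distinct
cylinders meet in at most $C$ elements. Hence Theorem~\ref{thm:jsj} applies
with $T^*=T_c$. Let $T_J$ be the tree of cylinders of a JSJ tree. It depends
only on $(J,\cA,\cH)$, so the family of trees $T_J$ is $\hL$-equivariant.

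The stabilizer $V$ of a vertex in $V_0(T_J)$ is a non-elementary vertex
stabilizer of the JSJ tree. Suppose that it is flexible, say not elliptic in
$T$. Then it is not elliptic in $T_c$. If it were small, the bound on
stabilizers of arcs in $T_c$ would make it virtually cyclic. So $V$ is QH with
finite fiber. The stabilizers of the incident edges of $T_J$ are parabolic or
locally virtually cyclic subgroups of $V$, and so are virtually cyclic.

Let $T'_J$ be obtained from $T_J$ by collapsing all edges which have infinite
stabilizer and are not incident to a flexible vertex of $V_0(T_J)$. Refine
$T_0$ by the trees $T'_J$ to obtain $\Sigma$. Then (a) holds, and vertex
stabilizers are finitely generated. Since $L$ does not lift,
Lemma~\ref{lem:glue} gives a vertex stabilizer $W$ satisfying (b).

We now enlarge the peripheral structure. The stabilizers of the vertices of
the sets $V_1(T_J)$ form an $\hL$-invariant family $\mathcal M$ with finitely
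many $L$-conjugacy classes. Let $M\in\mathcal M$ be non-parabolic. It is
normalized by some $\tau$ of degree $m>0$. By Lemma~\ref{lem:elem}(c), it
contains an element $e$ of infinite order, and $\tau e^p\tau^{-1}=e^q$ for
some $p,q\ne0$. By \eqref{eq:shift}, $e_{n+m}^p$ is conjugate to $e_n^q$ for
large $n$. So the maximal elementary subgroups containing the $e_n$ fall into
finitely many conjugacy classes. By Theorem~\ref{thm:comb}(a), we may add
representatives of the non-parabolic ones to the peripheral structure, for all
$M$. This changes neither the elementary subgroups nor the validity of (R1),
and all members of $\mathcal M$ become parabolic.

It remains to prove (c). The group $W$ is not finitely presented, so it is
neither virtually cyclic nor QH. If it is elementary, it is parabolic and we
are done. Otherwise it is the stabilizer of a subtree $T_W\subseteq T_J$ which
is collapsed to a vertex of $T'_J$ and contains no flexible vertex of
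$V_0(T_J)$. Edge stabilizers of $T_J$ are now parabolic, so we can refine
$T'_J$ at this vertex by $Y$. The minimal subtree of the result is an
$(\cA,\cH)$-tree, so the rigid vertex stabilizers of $T_W$ are elliptic in
$Y$. The remaining ones belong to $\mathcal M$ and are elliptic too. This
proves (c) if $T_W$ is a point. Otherwise, each edge stabilizer of $T_W$ is
infinite and parabolic, so it fixes exactly one point of $Y$. As $T_W$ is
connected, all its vertex stabilizers have the same unique fixed point. Since
$W$ permutes them, it fixes this point.
\end{proof}

From now on, the subgroups $H_i$, the graph $X$, the constant $N$ and the word
``parabolic'' refer to the enlarged structure. By (a), $W$ is normalized by an
element of positive degree. Also by (a), if $\tau\in\hL$ and
$W\cap\tau W\tau^{-1}$ is not virtually cyclic, then $\tau$ normalizes $W$,
and the normalizer of $W$ in $L$ is $W$. By (c),
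\begin{equation}\label{eq:oneend}
\text{$W$ does not split over a finite group relative to its parabolic subgroups.}
\end{equation}

Fix a finite generating set $F$ of $W$, and let $o_n\in G$ minimize
$\lambda_n=\max_{f\in F}d(o_n,f_no_n)$.

\begin{proposition}\label{prop:bounded}
The sequence $(\lambda_n)$ is bounded.
\end{proposition}

\begin{proof}
Otherwise $W$ acts on an $\R$-tree $Y$ as in Theorem~\ref{thm:stab}. Let
$A\le W$ be finitely generated, parabolic and of order $>N$, with $A_n$
contained in the conjugate of a peripheral subgroup by $c_n$. By
Lemma~\ref{lem:N}, $d(o_n,c_n)=O(\lambda_n)$, and $(c_n)$ defines the only
fixed point of $A$ in the ultralimit. This point belongs to the invariant
subtree $Y$. It follows that every infinite parabolic subgroup of $W$ fixes
exactly one point of $Y$. So arc stabilizers contain no infinite parabolic
subgroup. They are elementary by Lemma~\ref{lem:elem}(a).

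By \eqref{eq:oneend} and Theorems~\ref{thm:linnell}, \ref{thm:stab} and
\ref{thm:rips}, $Y$ is a graph of actions. Consider a vertex action which is
not a point.

If it is simplicial, choose in it an open arc containing no vertex and no
attaching point, and collapse the complement of its orbit in $Y$. This gives a
nontrivial tree contradicting Proposition~\ref{prop:W}(c).

If it is a line with dense orbits, then some finitely generated subgroup acts
on it as a group $\Z^2$ of translations. This subgroup is finite-by-abelian
and not virtually cyclic, hence parabolic by Lemma~\ref{lem:elem}. But it
fixes no point of $Y$, a contradiction.

Otherwise it is of Seifert type, and its kernel fixes a tripod and is finite.
The orbifold carries an arational foliation, so it contains an essential
simple closed geodesic (see \cite[Sections~5.1 and 8.1]{GL}). Point
stabilizers of the vertex action map to finite or boundary subgroups of the
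orbifold group. So this geodesic gives a nontrivial splitting of $W$ relative
to all subgroups elliptic in $Y$. Its edge group is virtually cyclic, and its
elements of infinite order act hyperbolically on $Y$. This again contradicts
Proposition~\ref{prop:W}(c).
\end{proof}

\subsection{Trees associated with ultrafilters}

Let $Z$ be the set of ultrafilters on $\N$ that contain $m\N$ for every $m$.
It is a nonempty compact subset of the Stone--\v Cech compactification of
$\N$. For $\eta\in Z$, call $A\le L$ {\em $\eta$-parabolic} if, for every
finitely generated $B\le A$, the group $B_n$ is parabolic for $\eta$-almost
all $n$. Our aim is the following.

\begin{proposition}\label{prop:key}
There are $\omega\in Z$, an element $\tau\in\hL$ of positive degree, and an
$\omega$-parabolic subgroup $P\le W$ with the following properties.
\begin{enumerate}[\rm (a)]
\item $P$ is a directed union of finitely generated $\tau$-invariant
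subgroups, one of which, say $P'$, does not lift.
\item If $P'\le A\le W$ and $A$ is parabolic or has property {\rm FA}, then
$A\le P$.
\end{enumerate}
\end{proposition}

For $\eta\in Z$, let $G^\eta$ and $H_i^\eta$ denote the ultrapowers. Let
$\mathbf G_\eta$ be the group obtained from $G$ by amalgamating $H_i^\eta$
along $H_i$ for every $i$.

\medskip\noindent{\bf Claim A.}
{\it The natural map $\mathbf G_\eta\to G^\eta$ is injective.}

\begin{proof}
A nontrivial element of the kernel is conjugate to a product
$h_1g_1\cdots h_rg_r$ with $r\ge1$, $h_j\in H_{i_j}^\eta\setminus H_{i_j}$
and $g_j\in G$, where $g_j\notin H_{i_j}$ if $j<r$ and $i_j=i_{j+1}$. Write
the $g_j$ as words in $X_0$. For $\eta$-almost all $n$ we get a closed path in
$X$ of fixed length, with edges $e_j$ labelled by the $n$th coordinates of the
$h_j$. The $X_0$-lengths of these labels tend to infinity along $\eta$. By
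(R3), for $\eta$-almost all $n$ there are linked edges $e_j,e_{j'}$ with
$j<j'$. Choose $j'-j$ minimal. The condition on $g_j$ excludes $j'=j+1$. Close
up the subpath strictly between $e_j$ and $e_{j'}$ by at most one edge
labelled in $H_{i_j}$. By minimality, $e_{j+1}$ is linked to no other edge of
this closed path. This contradicts (R3).
\end{proof}

The subgroup $\mathbf G_\eta\le G^\eta$ contains all sequences that are
bounded in $X$. By Proposition~\ref{prop:bounded}, the map
$w\mapsto(o_n^{-1}w_no_n)_n$ therefore embeds $W$ in $\mathbf G_\eta$. So $W$
acts on the Bass--Serre tree of $\mathbf G_\eta$. We call the cosets of $G$
{\em white} vertices and the cosets of the $H_i^\eta$ {\em black} vertices.

\medskip\noindent{\bf Claim B.}
{\it This action has the following properties.
\begin{enumerate}[\rm (a)]
\item A subgroup fixing two edges at a white vertex has order $\le C$.
\item Stabilizers of black vertices are $\eta$-parabolic. An $\eta$-parabolic
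subgroup of order $>N$ fixes exactly one black vertex.
\item A finitely generated subgroup fixing a white vertex is periodic.
\item If $A\le W$ is periodic and $A_n$ is non-elementary for $\eta$-almost
all $n$, then $A$ fixes exactly one vertex, and this vertex is white.
\end{enumerate}}

\begin{proof}
Part (a) is (R1), and the first assertion of (b) is clear. For the second,
uniqueness follows from (a), so it suffices to treat a finitely generated
group $A$. For some $i$ we have $o_n^{-1}A_no_n\le c_nH_ic_n^{-1}$ for
$\eta$-almost all $n$. By Lemma~\ref{lem:N} with $y=1$, the sequence $c=(c_n)$
is bounded in $X$. So $A$ fixes the vertex $cH_i^\eta$.

For (c), let $\mathbf a$ be a finite generating tuple. The tuples
$\mathbf a_n$ lie in a single conjugacy class of $G$ for $\eta$-almost all
$n$. Hence $\mathbf a_n=h\mathbf a_{n+m}h^{-1}$ for some $n$, $m>0$ and
$h\in G$. Applying $\nu^{-n}\pi$ shows that $\nu^{-n}(\pi(h))t^m$ centralizes
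$\mathbf a$.

In (d), equation \eqref{eq:shift} shows that
$o_n^{-1}\mathbf a_no_n=c_n\mathbf b c_n^{-1}$ for $\eta$-almost all $n$,
where $\mathbf b$ is a fixed tuple generating a non-elementary subgroup. The
entries of $\mathbf b$ move $c_n^{-1}$ by a bounded amount, so $c=(c_n)$ is
bounded by (R2). Thus $A$ fixes $cG$. It fixes no black vertex by (b), and
hence no other vertex.
\end{proof}

The group $W$ fixes no white vertex, since periodic subgroups lift. If it
fixes a black vertex for some $\eta$, then Proposition~\ref{prop:key} holds
with $P=P'=W$. So we assume that, for all $\eta\in Z$, the minimal
$W$-invariant subtree $T_\eta$ is not a point. By Claim~B(b), $T_\eta$ is
relative to the parabolic subgroups. By \eqref{eq:oneend}, its edge
stabilizers are infinite. Write $R_x$ for the stabilizer in $W$ of a white
vertex $x$.

\medskip\noindent{\bf Claim C.}
{\it The map $x\mapsto R_x$ identifies the white vertices of $T_\eta$ with a
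set $\Omega$ that does not depend on $\eta\in Z$. For each $x\in\Omega$ there
is $\tau_x\in\hL$ of positive degree, normalizing $W$, such that $R_x$
consists of the elements of $W$ commuting with some positive power of
$\tau_x$.}

\begin{proof}
There are at least two edges of $T_\eta$ at $x$. Choose a finitely generated
$A^x\le R_x$ containing more than $C$ elements of each of their stabilizers.
Let $A$ be finitely generated with $A^x\le A\le R_x$. By (R1), $A_n$ is
non-elementary for $\eta$-almost all $n$. By Claim~B(c), $A$ is centralized by
an element of some degree $m>0$. Then \eqref{eq:shift} shows that $A_n$ is
non-elementary for all large $n\in m\N$.

So, for any $\zeta\in Z$, Claim~B(d) shows that each such $A$ fixes a unique
vertex of the Bass--Serre tree of $\mathbf G_\zeta$. This vertex $x'$ is
white, lies in $T_\zeta$, and does not depend on $A$. Thus $R_x\le R_{x'}$.
Reversing the roles of $\eta$ and $\zeta$ gives $R_{x'}\le R_{x''}$ with
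$x''\in T_\eta$. Since $A^x$ fixes only $x$, we have $x''=x$. This proves the
first assertion.

Let $\tau_x$ have positive degree and centralize $A^x$. As $A^x$ is not
virtually cyclic, $\tau_x$ normalizes $W$. The centralizer of $A^x$ in $L$ is
finite by (R2). So any two elements of positive degree centralizing $A^x$ have
a common positive power. Hence every $A$ as above is centralized by a power of
$\tau_x$. Conversely, if $w\in W$ commutes with a positive power of $\tau_x$,
then $\langle A^x,w\rangle$ fixes a vertex by Claim~B(d), and this vertex is
$x$.
\end{proof}

There are finitely many $W$-orbits in $\Omega$, so we can choose all the
$\tau_x$ of the same degree $m$. Let $\Lambda$ be the group of elements of
$\hL$ that normalize $W$ and have degree divisible by $m$. For each $x$ we
have $\Lambda=W\langle\tau_x\rangle$, and $\tau_x$ normalizes $R_x$. So the
action of $W$ on $\Omega$ extends to $\Lambda$, and the stabilizer of $x$ is
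$R_x\langle\tau_x\rangle$. We are free to replace $m$ by a multiple, and the
$\tau_x$ by the corresponding powers.

\subsection{An invariant tree}

The action of $\Lambda$ on $\Omega$ need not preserve $T_\eta$. To obtain an
invariant tree we compare all the trees $T_\eta$.

An {\em $\eta$-block} is the set of neighbours of a black vertex of $T_\eta$.
Let $D_\eta$ be the graph on $\Omega$ in which two distinct points are
adjacent if they lie in a common $\eta$-block. This block is then unique. For
distinct $x,y\in\Omega$, we have the following criterion.
\begin{itemize}
\item[$(*)$] The points $x,y$ are adjacent in $D_\eta$ if and only if there
are finitely generated $B\le R_x$ and $B'\le R_y$, both of order $>N$, such
that $\langle B,B'\rangle$ is $\eta$-parabolic.
\end{itemize}
The condition is necessary because edge stabilizers are infinite. Conversely,
$\langle B,B'\rangle$ fixes a black vertex, which is adjacent to $x$ and to
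$y$ by Claim~B(a).

\medskip\noindent{\bf Claim D.}
{\it Let $\eta,\zeta\in Z$, and let $x,y$ lie in an $\eta$-block $\beta$. Then
all white vertices of the segment $[x,y]\subseteq T_\zeta$ lie in $\beta$.}

\begin{proof}
Suppose that such a vertex $z$ is not in $\beta$. Let $p\in T_\eta$ be the
black vertex defining $\beta$, with stabilizer $W_p$. By Claim~B(a),
$W_p\cap R_z$ is finite. The convex hull $Y$ of $\beta$ in $T_\zeta$ is
$W_p$-invariant. In $T_\eta$, replace the star of $p$ by a copy of $Y$
attached along $\beta$, and do the same equivariantly at the translates of
$p$. This gives a $W$-tree. An infinite parabolic subgroup fixes a black
vertex of $T_\eta$ and is elliptic in $T_\zeta$, so it is elliptic in the new
tree.

An edge of $[x,y]\subseteq Y$ at $z$ has finite stabilizer in the new tree.
Collapse all edges outside its orbit. The infinite groups $R_x$ and $R_y$ then
have distinct unique fixed points. So we have a nontrivial splitting, contrary
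to \eqref{eq:oneend}.
\end{proof}

A {\em block graph} is a graph in which the vertices of each embedded cycle
are pairwise adjacent. Each $D_\eta$ is a connected block graph, and
intersections of block graphs on $\Omega$ are block graphs. In a connected
block graph $D$, two maximal cliques share at most one vertex, and the
incidence graph $S(D)$ of vertices and maximal cliques is a tree. Call a path
$x_0,\dots,x_r$ in $D$ {\em taut} if $x_{j-1}$ and $x_{j+1}$ are always
distinct and non-adjacent. A taut path gives a geodesic of $S(D)$. So every
path in $D$ from $x_0$ to $x_r$ passes through all the $x_j$.

For a nonempty $U\subseteq Z$, put $D_U=\bigcap_{\eta\in U}D_\eta$.

\medskip\noindent{\bf Claim E.} {\it The graph $D_Z$ is connected.}

\begin{proof}
{\em Step 1. If $U$ is finite, any two points of an $\eta$-block $\beta$ are
joined by a path in $D_{U\cup\{\eta\}}$ that stays in $\beta$.} This is clear
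for empty $U$. To add $\zeta$ to $U$, replace each edge $\{u,v\}$ of the path
by the sequence of white vertices of $[u,v]\subseteq T_\zeta$. By Claim~D,
these lie in the $\xi$-block of $\{u,v\}$ for each $\xi\in U\cup\{\eta\}$. So
the new path is as required. In particular, $D_U$ is connected for finite $U$.

{\em Step 2. If $D_U$ is connected, a shortest path in $D_U$ between two
points of an $\eta$-block $\beta$ stays in $\beta$.} This path is taut in
$D_U$, and hence in $D_{U_0}$ for some finite $U_0\subseteq U$. Therefore its
vertices lie on the path given by Step~1 for $U_0$.

{\em Step 3. If $D_U$ and $D_V$ are connected, so is $D_{U\cup V}$.} Let
$\{x,y\}$ be an edge of $D_V$. By Step~2, a shortest path from $x$ to $y$ in
$D_U$ stays in the $\eta$-block of $\{x,y\}$ for each $\eta\in V$. So it is a
path in $D_{U\cup V}$.

{\em Step 4.} Since $W$ is finitely generated and $\Omega/W$ is finite, every
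connected $W$-invariant graph on $\Omega$ has a connected $W$-invariant
spanning subgraph with finitely many orbits of edges. Apply this to $D_\eta$.
By $(*)$, adjacency of a given pair is an open condition on $\eta$. So every
$\eta\in Z$ has a neighbourhood $U$ with $D_U$ connected. Compactness of $Z$
and Step~3 finish the proof.
\end{proof}

Fix $\omega\in Z$.

\medskip\noindent{\bf Claim F.}
{\it After replacing $m$ by a multiple, the graph
$D=\bigcap_{\tau\in\Lambda}\tau D_\omega$ is connected.}

\begin{proof}
Let $\{x,y\}$ be an edge of $D_Z$. By $(*)$ and compactness, there are
finitely many pairs $(B^j,B'^j)$ of finitely generated subgroups of $R_x$ and
$R_y$, of order $>N$, such that every $\eta\in Z$ contains one of the sets
\[
I_j=\{n:\langle B^j,B'^j\rangle_n\text{ is parabolic}\}.
\]
Then $\bigcup_jI_j$ contains $m'\N$ for some $m'$, for otherwise its
complement would belong to a member of $Z$. Let $\tau\in\Lambda$ have degree
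$q\in m'\Z$. For some $j$, we have $n+q\in I_j$ for $\omega$-almost all $n$.
By \eqref{eq:shift}, $\tau\langle B^j,B'^j\rangle\tau^{-1}$ is
$\omega$-parabolic. So $\tau x$ and $\tau y$ are adjacent in $D_\omega$ by
$(*)$.

By Claim~E, $D_Z$ has a connected $W$-invariant spanning subgraph with
finitely many orbits of edges. If $m$ is a multiple of the numbers $m'$ for
representatives of these orbits, then $D$ contains this subgraph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:key}]
The group $\Lambda$ acts on the tree $S=S(D)$, which we keep fixed when $m$ is
increased below. Each $\tau D_\omega$ is the adjacency graph of the tree
obtained from $T_\omega$ by twisting the action of $W$ by $\tau$. In each of
these {\em twisted trees}, Claim~B(a) holds and every infinite parabolic
subgroup fixes a unique black vertex. A maximal clique $p$ of $D$ lies in
exactly one block of each twisted tree, and is the intersection of these
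blocks. Thus a subgroup of $W$ fixes $p$ if and only if it fixes the
corresponding black vertex of every twisted tree.

It follows that the stabilizers $W_p$ are $\omega$-parabolic, and that
$|W_p\cap W_{p'}|\le C$ for $p\ne p'$. It also follows that $R_x$ fixes only
the vertex $x$ of $S$. So $S$ is a minimal $W$-tree and $S/W$ is finite.

Let $e=[x,p]$ be an edge with infinite stabilizer $W_e$. By Claim~C, a
positive power $\tau_x^j$ centralizes a subgroup of $W_e$ of order $>C$. This
subgroup fixes $p$ and $\tau_x^jp$. Hence $\tau_x^j$ fixes $e$. All orbits of
$\tau_x$ in $R_x$ are finite, so $W_e$ is a directed union of finitely
generated $\tau_x^j$-invariant subgroups.

Now let $p$ run over representatives of the $W$-orbits of maximal cliques, and
put $P=W_p$. Let $[x_i,p]$, for $1\le i\le r$, represent the $P$-orbits of
edges at $p$ with infinite stabilizer, and let $E_i$ be their stabilizers.
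After increasing $m$, we may assume for all these $p$ that $\tau_i=\tau_{x_i}$
fixes $[x_i,p]$, and that some $\tau\in\Lambda$ of degree $m$ fixes $p$.
Choose a finite set $F_p\subseteq P$ containing all $\tau_i\tau^{-1}$ and
$\tau^{-1}\tau_i$, with $P=\langle F_p,E_1,\dots,E_r\rangle$. Consider the
groups
\[
P'=\langle F_p,E'_1,\dots,E'_r\rangle,
\]
where $E'_i\le E_i$ is finitely generated and $\tau_i$-invariant. By the
choice of $F_p$, we have $\tau^{\pm1}E_i'\tau^{\mp1}\le P'$. If the $E_i'$ are
large enough, then also $\tau^{\pm1}F_p\tau^{\mp1}\subseteq P'$. So $P$ is a
directed union of finitely generated $\tau$-invariant groups $P'$.

Suppose that all these groups $P'$ lift, for all $p$. By
Lemma~\ref{lem:sharp}(c), $P$ has a lift fixed by $P\langle\tau\rangle$, the
stabilizer of $p$ in $\Lambda$. Each $R_x$ is a directed union of periodic
$\tau_x$-invariant subgroups, so it has a lift fixed by
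$R_x\langle\tau_x\rangle$. We thus obtain a $\Lambda$-equivariant family of
lifts of the vertex stabilizers of $S$. Consider an edge $e=[x,p]$. If $W_e$
is finite, it has only one lift. If it is infinite, the two induced lifts of
$W_e$ are fixed by a power $\tau_x^j$ as above, so they coincide by
Lemma~\ref{lem:sharp}(c). Then $W$ lifts by Lemma~\ref{lem:glue}, a
contradiction. This proves (a), for some $p$ and $P'$.

Let $A$ be as in (b). Since $P'$ does not lift, it lies in no $R_x$. So $p$ is
its only fixed vertex in $S$. If $A$ has property FA, it must therefore fix
$p$. If $A$ is parabolic, it fixes a black vertex in each twisted tree. This
is the vertex corresponding to $p$, because the infinite group $P'$ fixes no
other black vertex. Again $A$ fixes $p$.
\end{proof}

We can now finish the proof of Theorem~\ref{thm:main}(i). Let $P''\le P$ be
finitely generated and $\tau$-invariant. For all large multiples $n$ of the
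degree of $\tau$, the group $P''_n=\psi^n(P''^\sharp)$ is conjugate to
$P''^\sharp$. Since $P$ is $\omega$-parabolic and $\omega\in Z$,
\begin{equation}\label{eq:par}
\text{$P''^\sharp$ is a parabolic subgroup of $G$.}
\end{equation}
By Lemma~\ref{lem:sharp}(b), $\psi_\tau$ restricts to a non-injective
epimorphism from $P'^\sharp$ to itself. In particular $P'^\sharp$ is not
virtually cyclic. So it lies in a conjugate $hH_ih^{-1}$ of one of the
original peripheral subgroups. The group $Q=h^{-1}P'^\sharp h$ is as required.
\qed

\section{Proof of Theorem~1.1({\rm ii})}\label{sec:ii}

We keep the notation of the last paragraph, and put $H=hH_ih^{-1}$ and
$A=\pi(H)$. The group $A$ is finitely generated and contains $P'$, which is
not virtually cyclic because it does not lift.

If $\psi^n(H)$ is elementary for all $n$, then $A$ is parabolic by
Lemma~\ref{lem:elem}(c). This is the case under the first hypothesis of (ii).
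Otherwise some $\psi^n(H)$ is an acylindrically hyperbolic quotient of $H$.
Under the second hypothesis it has property FA, and so does its quotient
$\nu^n(A)\cong A$. In both cases $A$ is elliptic in $\Sigma$. The only vertex
of $\Sigma$ fixed by $P'$ is the one with stabilizer $W$. So $A\le W$, and
Proposition~\ref{prop:key}(b) gives $A\le P$.

Choose a finitely generated $\tau$-invariant $P''\le P$ containing $A$, and
put $Q''=P''^\sharp$. This group is parabolic by \eqref{eq:par}, and it
contains the infinite subgroup $P'^\sharp$ of $H$. Hence $Q''\le H$ by (R1).
By \eqref{eq:absorb}, for large $j$,
\[
\psi_\tau^j(H)\le\psi_\tau^j(Q'')=Q''\le\psi_\tau^j(H).
\]
So $\varphi=\psi_\tau^j|_H$ is an endomorphism of $H$ with
$\varphi^2(H)=\varphi(H)=Q''$. It is not injective on $P'^\sharp\le Q''$.
Thus $H\cong H_i$ is not eventually Hopfian. \qed

\section{Proof of Theorem~1.1({\rm iii})}\label{sec:iii}

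Let $\varphi$ be an endomorphism of $H$ such that $Q=\varphi(H)$ satisfies
$\varphi(Q)=Q$ and contains an element $z\ne1$ of $\ker\varphi$. Then
$H=(\ker\varphi)Q$. As $H$ is finitely generated,
$H=\langle Q,r_1,\dots,r_\ell\rangle$ for some nontrivial elements
$r_j\in\ker\varphi$, where we may take $r_1=z$. In $H*\langle x\rangle$, put
\[
u_j=r_j\,x^{j}\,z\,x^{2j}\,z\,x^{-3j}\qquad(1\le j\le\ell),
\]
and form the multiple HNN-extension
\[
G=\langle\, H*\langle x\rangle,\ y_2,\dots,y_\ell \mid
y_j^{-1}u_jy_j=u_1\ \ (2\le j\le\ell)\,\rangle .
\]
This group contains $H$ properly. It is torsion-free or finitely presented
whenever $H$ is.

Along the axis of $u_j$ in the Bass--Serre tree of $H*\langle x\rangle$, the
exponents of $x$ read periodically $j,2j,-3j$ in one direction and
$3j,-2j,-j$ in the other. An element carrying the axis of $u_j$ to that of
$u_i$ preserves these exponents. So $i=j$, and the element translates the axis
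by a whole number of periods. Edge stabilizers are trivial, so it is a power
of $u_j$. Hence $E(u_j)=\langle u_j\rangle$, and these subgroups are pairwise
non-conjugate. By Theorem~\ref{thm:comb}(a), $H*\langle x\rangle$ is
hyperbolic relative to $\{H,\langle u_1\rangle,\dots,\langle u_\ell\rangle\}$.
By parts (b) and (c) of that theorem, $G$ is hyperbolic relative to
$\{H,\langle u_1\rangle\}$, and then relative to $H$.

Let $\psi$ agree with $\varphi$ on $H$ and fix $x$ and the $y_j$. It sends
every $u_j$ to $1$, so it defines an endomorphism of $G$. It kills $z\ne1$.
Its image contains $Q$, $x$ and the $y_j$. So the image contains $z$, then
$u_1$, then every $u_j$, and finally every $r_j$. Therefore $\psi$ is
surjective. \qed

\begin{remark}
The one-relator group $H=\langle a,s\mid s^{-1}a^{12}s=a^{18}\rangle$ is
Hopfian \cite{CL}, but not eventually Hopfian. Indeed, put $b=a^6$, and let
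$\varphi(a)=b$ and $\varphi(s)=s$. Since $s^{-1}b^2s=b^3$, the group
$\varphi^2(H)=\langle b^6,s\rangle$ contains $b^9$, $b^3$, $b^2$ and $b$. So
it equals $\varphi(H)$. The commutator $[s^{-1}bs,b]\in\varphi(H)$ is
nontrivial by Britton's Lemma, and its image is $[b^9,b^6]=1$. Thus a Hopfian
Baumslag--Solitar group is already the peripheral subgroup of a finitely
presented torsion-free non-Hopfian group.
\end{remark}

\section{Proof of Theorem~1.1({\rm iv})}\label{sec:iv}

Let $Q=\langle a,s\mid s^{-1}a^2s=a^3\rangle$, with its well-known
non-injective epimorphism $\alpha$ given by $a\mapsto a^2$ and $s\mapsto s$.
Put
\[
R=\langle p,q\mid p^2=q^3=1\rangle,\qquad B=Q*_{s=pq}R.
\]
Since $s$ normally generates $Q$, the group $B$ is normally generated by $p$
and $q$. So it has no nontrivial torsion-free quotient.

\medskip\noindent{\bf Claim G.}
{\it There are a finitely generated torsion-free group $H\ge Q$ and an
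epimorphism $f\colon H\to B$ extending $\alpha$, such that every nontrivial
normal subgroup of $H$ contains $\ker f$.}

\begin{proof}
Let $\Gamma_0$ be the free product of $Q$ and a free group of rank two. Extend
$\alpha$ to an epimorphism $f_0\colon\Gamma_0\to B$ by sending the free
generators to $p$ and $q$. Enumerate the pairs
$(g_j,z_j)\in\Gamma_0\times\ker f_0$, $j\ge0$. We construct successive
quotients $\Gamma_j$ of $\Gamma_0$ which are torsion-free, contain $Q$, are
hyperbolic relative to $Q$, and on which $f_0$ induces a map $f_j$. Each
$\Gamma_j$ is then non-elementary, since $f_j(Q)\ne B$.

If $g_j$ or $z_j$ is trivial in $\Gamma_j$, put $\Gamma_{j+1}=\Gamma_j$.
Otherwise $\llangle g_j\rrangle$ and $\ker f_j$ are infinite normal subgroups
of $\Gamma_j$. Such subgroups are non-elementary by (R1), and two of them
cannot commute by (R2). So $S=\llangle g_j\rrangle\cap\ker f_j$ is nontrivial
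and normal, hence non-elementary. Take $w\in S$ as in Theorem~\ref{thm:sc},
and put $\Gamma_{j+1}=\Gamma_j/\llangle z_jw\rrangle$. The map $f_j$ descends,
and $z_j\in\llangle g_j\rrangle$ in $\Gamma_{j+1}$. The direct limit $H$ of the
$\Gamma_j$ has the required properties.
\end{proof}

A non-injective endomorphism of $H$ factors through $B$ and has torsion-free
image, so it is trivial. In particular, $H$ is eventually Hopfian.

The group $R$ is hyperbolic, and $E(pq)=\langle pq\rangle$ because no
nontrivial power of $pq$ is conjugate to its inverse and $pq$ is not a proper
power. By Theorem~\ref{thm:comb}(a) and (b), $G_0=H*_{s=pq}R$ is hyperbolic
relative to $H$. Its subgroup $\langle Q,R\rangle$ is a copy of $B$. Since
$f(s)=s$, there is an endomorphism $\Phi$ of $G_0$ which equals $f$ on $H$ and
the identity on $R$. We have $\Phi(G_0)=B=\Phi(B)$, and $\Phi|_Q=\alpha$ is
not injective. So $G_0$ is not eventually Hopfian.

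By Theorem~\ref{thm:main}(iii), some finitely generated non-Hopfian group is
hyperbolic relative to $G_0$. By Theorem~\ref{thm:comb}(c), it is hyperbolic
relative to $H$. \qed

\end{document}
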